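\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\G}{{\rm G}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Parallel and nearly parallel $\G_2$-structures on the same manifold]{Parallel and nearly parallel $\G_2$-structures\\ on the same closed manifold}
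\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed $2$-connected seven-manifold which admits both a metric with holonomy $\G_2$ and infinitely many nearly parallel $\G_2$-structures. In particular, a closed manifold with holonomy $\G_2$ can also be an Einstein manifold of positive scalar curvature. The nearly parallel structures are obtained from circle bundles over a half-flat torus bundle over a K3 surface by gluing in the Atiyah--Hitchin manifold together with its double cover. The parallel structure is a twisted connected sum with $b_3=17$.
\end{abstract}

\maketitle

\section{Introduction}

A $\G_2$-structure on a seven-manifold is a positive three-form $\varphi$. It determines a metric $g$ and a four-form $\psi=*\varphi$. The structure is \emph{parallel} if $d\varphi=0$ and $d\psi=0$, and it is \emph{nearly parallel} if
\[ d\varphi=4\psi . \]
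In the first case, $g$ has a parallel spinor and is Ricci-flat. In the second case, $g$ has a real Killing spinor and satisfies ${\rm Ric}=6g$.

Both geometries are built on half-flat $\SU(3)$-structures. Parallel $\G_2$-structures arise from them by the Hitchin flow, \cite{Hi1}. Nearly parallel ones appear on circle bundles over half-flat manifolds when flux compactifications of string theory are lifted to eleven dimensions. The relation to $\G_2$-geometry and to flux compactifications is the motivation for the classification of left-invariant half-flat structures in \cite{SH}, which was our starting point. Here, we use a half-flat structure to decide a global question: can one closed manifold carry both kinds of $\G_2$-structures?

The question belongs to the problem, raised in \cite{Be}, to what extent a smooth manifold determines the sign of its Einstein constants. Positive and negative constants can coexist, see \cite{CL} and, more recently, \cite{LL}. The coexistence of zero and positive constants is studied by LeBrun in \cite{Le}. He proves that a closed seven-manifold with holonomy in $\G_2$ admits no Sasaki--Einstein metric and leaves open whether it can admit any positive Einstein metric. One difficulty is the first Pontryagin class. It has infinite order on a closed manifold with holonomy $\G_2$, whereas it is a torsion class on all nearly parallel examples surveyed in \cite{Al}.

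New nearly parallel $\G_2$-manifolds have been found very recently, see \cite{SS} and \cite{Zh}. The work closest to ours concerns scale separation. It was proposed in \cite{CJVVW} and \cite{VH} that circle bundles over the half-flat Iwasawa manifold, completed by Atiyah--Hitchin spaces, carry nearly parallel $\G_2$-structures of arbitrarily small diameter. The existence of nearly parallel manifolds of arbitrarily small diameter is established in \cite{CES}. Our leading order ansatz is a K3 version of this proposal, and the way in which the Atiyah--Hitchin spaces are inserted goes back to Sen and Foscolo, \cite{Fo}.

We answer the question in the affirmative. Theorem \ref{main} states that \emph{there is a closed $2$-connected seven-manifold with $b_3=17$ which admits a metric with holonomy $\G_2$ and a sequence of nearly parallel $\G_2$-structures whose diameters tend to zero.}

After the preliminary section \ref{prelim}, a sequence of seven-manifolds $M_n$ with approximate solutions is constructed in section \ref{constr}. If only the Atiyah--Hitchin manifold $D_0$, or only its double cover $D_1$, were glued in, the first Pontryagin class would be a torsion class. We therefore use both. This has an analytic cost, since $D_1$ has an $L^2$-harmonic form which spoils the usual weighted estimate. In section \ref{analysis}, we show that the deck transformation of $D_1$ extends to the complement of the $D_0$-region and that every small solution is invariant under it to all orders near the copies of $D_1$. This restores the estimate and yields exact solutions.

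In section \ref{topology}, we prove that $M_n$ is $2$-connected with torsion-free homology and has one of two diffeomorphism types. Its third Betti number is smaller than that of any perpendicular twisted connected sum. In section \ref{tcs}, both types are realised as twisted connected sums by combining two ideas from the literature, namely building blocks from pencils with reducible base curve, \cite{CHNP1}, and non-perpendicular matchings, \cite{CN}. Some numerical data are collected in the appendix.

\section{Preliminaries}
\label{prelim}

\subsection{Nearly parallel $\G_2$-structures}

Let $\varphi$ be a $\G_2$-structure on $M$. Then $dt\wedge\varphi+\psi$ is a $\Spin(7)$-structure on $\bR\times M$. The tangent space to the orbit of $\Spin(7)$-forms contains all anti-self-dual four-forms $dt\wedge\xi-*\xi$, see \cite{Jo}. Hence, there is a smooth $\G_2$-equivariant map $q$ from small three-forms to four-forms, vanishing to second order at zero, such that
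\[ dt\wedge(\varphi+\xi)+\psi-*\xi+q(\xi) \]
is always a $\Spin(7)$-form. The next lemma adapts Joyce's method of deforming $\Spin(7)$-structures and makes gauge fixing unnecessary.

\begin{lemma}
\label{cone}
Let $M$ be closed and simply connected and let $\la>0$. Suppose that $\xi$ is a smooth three-form with $|\xi|$ below a universal constant and
\begin{equation}
\label{eq}
d\xi+\la *\xi=\la\, q(\xi)+(\la\psi-d\varphi).
\end{equation}
Then $M$ admits a nearly parallel $\G_2$-structure of diameter at most $C\la\,{\rm diam}(M,g)$, with $C$ universal.
\end{lemma}

\begin{proof}
By \eqref{eq}, the above $\Spin(7)$-form becomes closed after multiplication by $e^{\la t}$. It is therefore parallel for its metric $\hat g$, which is uniformly equivalent to $e^{\la t/2}(dt^2+g)$. Translations in $t$ are homotheties, so $S^1\times M$ is locally, but not globally, conformal parallel. By \cite{Ga} and \cite[Theorem B]{IPP}, the universal cover of such a closed manifold is the cone over a nearly parallel $\G_2$-manifold. The radial function $s$ is the distance to the apex. Thus, it is comparable to $\la^{-1}e^{\la t/4}$ and satisfies $\partial_ts=\la s/4$. It follows that the link $\{s=1\}$ is a graph over $M$. The slice $e^{\la t/4}=\la$ has diameter at most $C\la\,{\rm diam}(M,g)$, and its radial projection onto the link is uniformly Lipschitz.
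\end{proof}

\subsection{The Atiyah--Hitchin manifold and its double cover}
\label{AH}

We refer to \cite{AHi} and \cite{Fo} for the following facts. Let $D_0$ be the Atiyah--Hitchin manifold, $D_1$ its universal cover and $\iota$ the deck involution. Both are complete hyperk\"ahler four-manifolds with an isometric action of $\SO(3)$ which rotates the three K\"ahler forms. The manifold $D_1$ retracts onto a sphere of self-intersection $-4$, on which $\iota$ is the antipodal map. In particular, $D_k$ has Euler characteristic $k+1$.

A \emph{real structure} on a circle bundle is a lift of an involution of the base to an involution which inverts the circle action. The end of $D_k$ is the quotient of a circle bundle over the complement of a ball in $\bR^3$ by a real structure covering $-1$. Let $\theta$ be the $\SO(3)$-invariant connection form of period one. Then
\begin{equation}
\label{flux}
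\int_{S^2}d\theta=-(4-2k),
\end{equation}
and the K\"ahler forms are $\theta\wedge dy_1+dy_2\wedge dy_3$ and its cyclic permutations, up to terms $O(r^{-1})$ with corresponding decay of all derivatives. The curvature is $O(r^{-3})$. On the end, $\iota$ is the half turn of the circle. The circle generates $\pi_1(D_0)$ and is the element of order two in the fundamental group $\bZ_4$ of the end of $D_1$.

Consider the sphere bundle of an oriented Euclidean vector bundle of rank three over a manifold $L$. The end of $D_k$ defines a standard circle bundle on it, with a real structure covering the antipodal map. Any other such bundle of the same fibre degree differs from the standard one by a real line bundle on $L$. We call the class of this line bundle in $H^1(L;\bZ_2)$ the \emph{twist}. The quotient by the real structure is the boundary of a $D_k$-bundle over $L$ if the twist vanishes. For $k=1$, this holds for every twist, since the half turn extends to $D_1$.

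\begin{lemma}
\label{liouville}
Let $\delta>0$. A closed and coclosed form on $\bR^3\times D_0$ which is bounded by $C(1+r)^{-\delta}$ vanishes.
\end{lemma}

\begin{proof}
A bounded harmonic form on the product of $\bR^3$ with a manifold of bounded geometry and subexponential volume growth is constant along $\bR^3$, see \cite[Lemma A.1]{Wa}. So it suffices to treat closed and coclosed forms $\beta=O(r^{-\delta})$ on $D_0$. The Weitzenb\"ock formula has no curvature term except on anti-self-dual two-forms, and the maximum principle disposes of all other types. If $\beta$ is anti-self-dual, the refined Kato inequality $|\nabla\beta|^2\ge\frac32|d|\beta||^2$ shows that $u=|\beta|^{1/2}$ satisfies $d^*du\le Cr^{-3}u$. Comparison with the functions $r^{-a}$, $0<a<1$, yields $u=O(r^{-a})$ for all $a<1$. Thus $\beta\in L^2$, and $D_0$ has no non-zero $L^2$-harmonic form, \cite{Hi2}.
\end{proof}

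\subsection{Two-connected seven-manifolds and twisted connected sums}
\label{tcsprelim}

All results of this subsection are stated in \cite[Section 2]{CN}. Let $M$ be a closed $2$-connected seven-manifold with torsion-free $H^4(M)$. The spin class $p_M=\frac12p_1(M)$ is even, and we denote its greatest divisor by $d(M)$. If $d(M)$ divides $12$, the pair $(b_3(M),d(M))$ determines $M$ up to diffeomorphism.

A \emph{building block} is a projective threefold $Z$ with a morphism to $\bP^1$ and a smooth anticanonical K3 fibre $X$, such that $[X]$ is indivisible, $H^3(Z)$ is torsion-free and the image $\Lambda$ of $H^2(Z)\to H^2(X)$ is primitive. We only use blocks for which $H^3(Z)=0$ and $[X]$ generates the kernel of this map. A \emph{matching} of two blocks is an identification of $X_+$ and $X_-$ as smooth manifolds with the following property. There are pairwise orthogonal positive classes $k_+,k_-,k_0$ such that $k_\pm$ is the restriction of a K\"ahler class of $Z_\pm$ and the period plane of $X_\pm$ is spanned by $k_\mp$ and $k_0$.

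\begin{proposition}[\cite{Ko}, \cite{CHNP2}]
\label{tcsprop}
A matching defines a closed simply connected manifold $M$ with holonomy $\G_2$. Write $\mathrm{K}$ for the K3 lattice and $T_\pm=\Lambda_\pm^\perp$. Then $H^2(M)=\Lambda_+\cap\Lambda_-$ and
\[ H^3(M)\cong\bZ\oplus \mathrm{K}/(\Lambda_++\Lambda_-)\oplus(\Lambda_+\cap T_-)\oplus(\Lambda_-\cap T_+). \]
The torsion of $H^4(M)$ is that of the cokernels of the two maps $\Lambda_\mp\to\Lambda_\pm^*$. If it vanishes, $d(M)$ is the greatest common divisor of the numbers $c_2(Z_\pm)\cdot D$, where $D$ runs through the classes in $H^2(Z_\pm)$ whose restriction is orthogonal to $\Lambda_\mp$.
\end{proposition}

\section{Construction of seven-manifolds over a half-flat torus bundle}
\label{constr}

\subsection{A K3 surface with two involutions}

Let $\Gamma=\{1,\sigma_1,\sigma_2,\sigma_3\}\cong\bZ_2^2$.

\begin{lemma}
\label{k3}
There is a K3 surface $X$ with a hyperk\"ahler triple $(\omega_1,\omega_2,\omega_3)$, $\int\omega_i^2=1$, and an action of $\Gamma$ such that $\sigma_i$ fixes $\omega_i$ and negates the other two forms, and such that the following holds.
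\begin{enumerate}[(i)]
\item The involution $\sigma_3$ is free. The fixed sets $\Sigma_1$, $\Sigma_2$ of $\sigma_1$, $\sigma_2$ are disjoint connected surfaces of genus $3$ and $7$.
\item The quotient $Q=X/\Gamma$ is a homotopy four-sphere. The images $S_1$, $S_2$ of $\Sigma_1$, $\Sigma_2$ are non-orientable, with Euler characteristics $-2$ and $-6$.
\item For $i=1,2$, the class $[\omega_i]$ is a positive multiple of $[\Sigma_i]$. The class $[\omega_3]$ is a multiple of an integral class.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_2$ be the blow-up of $\bP^2$ in three general real points. Take a real section $f$ of $-2K$ with smooth zero set which is positive on the real locus, for instance a small perturbation of a sum of squares. Let $X$ be the double cover $\{v^2=f\}$ and $\sigma_2$ the deck transformation. Conjugation has two lifts. One of them, $\sigma_3$, is free, and the other, $\sigma_1$, fixes a double cover of the real locus $S_1=\#^4\bR\bP^2$. Yau's theorem gives a triple with the required symmetry. Let $I_i$ be the complex structures. The surface $\Sigma_i$ is $I_i$-holomorphic, hence orientable, and (i) follows. The quotient $Q$ is simply connected and has Euler characteristic two. Since $\sigma_3$ reverses the orientation of $\Sigma_i$, we obtain (ii).

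By Yau's theorem, we can move $[\omega_i]$ within the $I_i$-K\"ahler classes of the right symmetry without changing the other two forms. First, we make $[\omega_2]$ proportional to the ample class $[\Sigma_2]$. Next, we choose $[\omega_3]$ generic in $H^2(X;\bR)^{\sigma_3}$, which is possible because $b_2(Q)=0$.

We claim that $\Sigma_1$ is now ample for $I_1$. Otherwise, there is a smooth rational $I_1$-curve $C$ disjoint from $\Sigma_1$. By genericity, $\sigma_3^*[C]=-[C]$, so the antiholomorphic map $\sigma_3$ preserves $C$. As $\sigma_1$ has no fixed point on $C$, the curves $C$ and $\sigma_1C$ are distinct and have even intersection number. The Hodge index theorem gives $(C+\sigma_1C)^2<0$, so they are disjoint. Then $C/\sigma_3$ embeds in $Q$ with odd self-intersection, which is impossible. Hence, we can make $[\omega_1]$ proportional to $[\Sigma_1]$. Finally, we perturb $[\omega_3]$ to a rational ray.
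\end{proof}

For $i=1,2$, the complex surface $R_i=X/\sigma_i$ is simply connected, and $[\Sigma_i]=-2K_i$ in $H_2(R_i)$, where $K_i$ is the canonical class. We have $b_2(R_1)=8$, $b_2(R_2)=4$, $K_1^2=2$ and $K_2^2=6$. In particular, both $K_i$ are primitive. The double cover $R_1\to Q$ is branched along $S_2$, and $R_2\to Q$ is branched along $S_1$.

Let $\cA_i$ be the sign system of $R_i\to Q$ with fibre $\bZ$, extended by zero over the branch surface. Chains with coefficients in $\cA_i$ form the kernel of $C_*(R_i)\to C_*(Q)$. Therefore,
\begin{equation}
\label{HA}
H_2(Q;\cA_i)=H_2(R_i),\qquad H_3(Q;\cA_i)=\bZ_2,\qquad H_p(Q;\cA_i)=0\ \text{ otherwise}.
\end{equation}
Reducing modulo two and taking the boundary, we obtain maps
\[ \partial:H_p(Q;\cA_1)\to H_p(Q,S_2;\bZ_2)\to H_{p-1}(S_2;\bZ_2). \]
For $p=2$, this induces an isomorphism on $H_2(R_1)\otimes\bZ_2$, so $\partial K_1\neq0$. For $p=3$, the generator is mapped to $[S_2]$.

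\subsection{The manifolds $M_n$}
\label{manifolds}

Put $m_1=6$ and $m_2=4$. The line bundle of the divisor $\Sigma_i$ is pulled back from $R_i$. Hence $\sigma_i$ acts on it linearly and negates the defining section, while the other two involutions act antilinearly. Let $N\to X$ be the product of the unit circle bundles of the $m_i$-th powers. It has equivariant connection forms $\vartheta_i$ of period one such that $-d\vartheta_i$ is the harmonic representative of $m_i[\Sigma_i]$. Since $m_i$ is even, the defining sections trivialise $N$ over $X^\circ=X\setminus(\Sigma_1\cup\Sigma_2)$, with coordinates $x,y\in\bR/\bZ$ such that $\sigma_1(x,y)=(x,-y)$ and $\sigma_2(x,y)=(-x,y)$.

On $N/\sigma_3$, the maps $\sigma_1$ and $\sigma_2$ induce the same involution. Its fixed set $L$ has four components, namely
\[ L_1=\{y=0\},\ L_1'=\{y=\tfrac12\}\ \text{ over }S_1,\qquad L_2=\{x=0\},\ L_2'=\{x=\tfrac12\}\ \text{ over }S_2. \]
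We use the same letters for their preimages in $N$.

Let $F$ be the Heisenberg manifold $\bR^3/\!\sim$, where
\[ (x,y,t)\sim(x+1,y,t-y)\sim(x,y+1,t)\sim(x,y,t+1). \]
It is a circle bundle over $T^2$ with connection $dt+x\,dy$, and both $\sigma_1$ and $\sigma_2$ lift by $t\mapsto-t$. This defines an equivariant circle bundle over $X^\circ\times T^2$, which we extend to $N\setminus L$ as follows. We may assume that the defining section of $\Sigma_1$ equals the normal coordinate $z$ near $\Sigma_1$. With $u=\arg z/2\pi$, the smooth fibre coordinates of $N$ are $x+m_1u$ and $y$. For $|y|<\frac12$, the function $t'=t+xy$ is a fibre coordinate of $F$. We declare $t'\pm2u$ to be a smooth fibre coordinate for $0<\pm y<\frac12$. The action of $\Gamma$ extends. The resulting bundle has degree of absolute value $4$ around $L_1$, and the remaining degree $m_1-4=2$, of the same sign, sits at $L_1'$. Over $\Sigma_2$, we proceed in the same way with $u$ in place of $2u$, so that the total degree $m_2=4$ is divided equally between $L_2$ and $L_2'$. We call this circle bundle $P_0$.

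Near $L_1$, the bundle $P_0$ is the square of a bundle of degree $\pm2$ with real structure, so its twist vanishes. Near $L_2$, it is pulled back along the $y$-circle, so its twist comes from $H^1(S_2;\bZ_2)$. The twists at $L_1'$ and $L_2'$ are non-trivial on the circle fibres of $L_i'\to S_i$, because $F$ has holonomy $-1$ along the circles $y=\frac12$ and $x=\frac12$.

We now tensor $P_0$ with line bundles on the Enriques surface $X/\sigma_3$ which have a real structure. This changes the twists by the first Stiefel--Whitney class of the real part over $S=S_1\cup S_2$. Every anti-invariant integral two-cycle in $X/\sigma_3$ is the zero set of a real section of such a bundle, and the Stiefel--Whitney class is dual to the curve which the cycle cuts out on $S$. The complex of anti-invariant chains has first homology $H_1(X/\sigma_3)=\bZ_2$. So these curves fill a subgroup of index at most two in $H_2(Q,S;\bZ_2)=H_1(S;\bZ_2)$. Put $w=w_1(S_2)$. Since $H^1(S_2;\bZ_2)=\bZ_2^8$, there is a bundle $\cL$ such that $P_0\otimes\cL$ has twist zero at $L_1$ and a twist $\chi\in H^1(S_2;\bZ_2)$ at $L_2$ with
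\begin{equation}
\label{chi}
\chi\neq0,\qquad\chi\neq w,\qquad\chi+w\ \text{ is not dual to }\ \partial K_1.
\end{equation}
Moreover, we fix a bundle $\cL'$ which is the square of a bundle with real structure and has an equivariant connection of curvature $h\,\omega_3$, $h>0$. It exists by Lemma \ref{k3}(iii), by taking the tensor product of the $\Gamma$-translates of a line bundle.

For $n\ge1$, let $P$ be the circle bundle $P_0\otimes\cL\otimes(\cL')^n$. The group $\Gamma$ acts freely on $P$. We define $M_n$ by filling the four ends of $P/\Gamma$, with a $D_0$-bundle over $L_1$ and with $D_1$-bundles over $L_1'$, $L_2$ and $L_2'$.

\subsection{Approximate solutions}
\label{approx}

For $i=1,2$, put $e^i=\ell_i\vartheta_i$, where $\ell_i$ is the fixed multiple of a parameter $\la$ for which $de^i=-\la\omega_i$. The forms
\[ \omega=e^{12}-\omega_3,\qquad\Psi=(e^2-{\rm i}e^1)\wedge(\omega_1-{\rm i}\omega_2) \]
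satisfy $d\omega=-\la\,{\rm Re}\,\Psi$ and thus define a half-flat $\SU(3)$-structure on $N$. We determine $\la$ and $\eps$ by
\[ \eps=\tfrac52\la\,\ell_1\ell_2,\qquad \eps nh=\tfrac32\la . \]
Then $\eps$ is a fixed multiple of $\la^3$, and $\la\to0$ as $n\to\infty$. From now on, constants do not depend on $n$.

We give $\cL$ a connection which is pulled back from $\Sigma_i$ near $\Sigma_i$. Its product with $dt+x\,dy$ is invariant under dilation of the normal coordinate $z$. On the normal bundle of $\Sigma_i$, we fix an equivariant connection which equals this product for $|z|\ge1$, is smooth away from $L$, and is the twisted standard connection near $L$. We transplant it to $|z|\le\la$ by dilation and add the connection of $(\cL')^n$. Let $e^3$ be $\eps$ times the resulting connection form on $P$.

Let $r$ be the distance to $L$ in $N$. Since $\vartheta_1-dx$ and $\vartheta_2-dy$ are of order $r^{-1}$, we have, for $r\ge c\la$ and any fixed $c>0$,
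\begin{equation}
\label{de}
de^1=-\la\omega_1,\qquad de^2=-\la\omega_2,\qquad de^3=\la\big(\tfrac52e^{12}+\tfrac32\omega_3\big)+O(\la^2/r).
\end{equation}
Here and below, each derivative of an error term costs a factor $r^{-1}$. Let $\mathbf d$ be the derivation defined by the right hand sides of \eqref{de}, divided by $\la$ and without the error term. The forms
\[ \varphi_0=e^{123}-\sum_ie^i\wedge\omega_i,\qquad\psi_0=\vol_X-\sum_{(ijk)\ \rm cyclic}e^{jk}\wedge\omega_i \]
define a $\Gamma$-invariant $\G_2$-structure on $P$. From $\omega_i\wedge\omega_j=2\delta_{ij}\vol_X$, we obtain
\begin{equation}
\label{smeared}
\mathbf d\varphi_0=\psi_0,\qquad\mathbf d\psi_0=0 .
\end{equation}

\begin{lemma}
\label{nondeg}
Let $\mathcal V$ be spanned by $e^{123}$ and the forms $e^i\wedge\eta$, where $\eta$ is a harmonic two-form on $X$. Then $*\mathbf d+1$ is an automorphism of $\mathcal V$.
\end{lemma}

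\begin{proof}
If $\eta$ is anti-self-dual, then $*\mathbf d$ annihilates $e^1\wedge\eta$ and $e^2\wedge\eta$ and multiplies $e^3\wedge\eta$ by $-\frac52$. For $\xi=se^{123}-\sum t_ie^i\wedge\omega_i$, the equation $\mathbf d\xi+*\xi=0$ reads
\[ t_1=t_2=-s,\qquad 7t_3=3s,\qquad s=-2t_1-2t_2+3t_3, \]
which forces $\xi=0$.
\end{proof}

We fix a small $c_0>0$ such that the four regions $r\le3c_0\la$ are disjoint and lie where the connection was chosen to be standard. The regions $r\le c_0\la$ in $M_n$ are called \emph{tubes}. On the \emph{cores} $r\le C\eps$, we redefine $r$ as a smooth function comparable to $\eps$.

\begin{proposition}
\label{approxprop}
There is a $\G_2$-structure $\varphi$ on $M_n$ which equals $\varphi_0$ outside the tubes, is $\iota$-invariant on the three $D_1$-tubes, and satisfies
\begin{equation}
\label{error}
|\nabla^j(d\varphi-\la\psi)|+|\nabla^jd\psi|\le C_j\,r^{-j}\min(1,\la^2/r^2)\qquad\text{for all }j .
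\end{equation}
\end{proposition}

\begin{proof}
Outside the tubes, \eqref{error} follows from \eqref{de} and \eqref{smeared}. Next, we check the sign in \eqref{flux}. Along $\Sigma_i$, write $\omega_i=\tau+\nu$ as the sum of the tangential and the normal area form. Then $\varphi_0$ restricts to the volume form $-e^i\wedge\tau$ on the components of $L$ over $\Sigma_i$. The normal K\"ahler form which is paired with $-e^i$ is $-(e^3\wedge e^2+\nu)$ for $i=1$ and $-(e^3\wedge(-e^1)+\nu)$ for $i=2$. Thus, \eqref{flux} requires that $de^3$ has negative flux with respect to the orientations $e^2\wedge\nu$ and $-e^1\wedge\nu$, respectively. This is the case, since
\[ d(dx\wedge dy)=-m_1\,\delta_{\Sigma_1}\wedge dy+m_2\,dx\wedge\delta_{\Sigma_2} \]
as currents on $N$.

The normal connection of $\Sigma_i$ induces a connection on each $D_k$-bundle. On this bundle, consider the form $f^{123}-\sum f^a\wedge\omega_a^{\rm AH}$, where $f^a$ is an orthonormal coframe of $L$ and $\omega_a^{\rm AH}$ is the corresponding triple of $D_k$, scaled to circle length $\eps$. This $\G_2$-structure is invariant under $\iota$. Its torsion is bounded, since it only involves the curvature of the connection and the torsion of the induced connection on $TL$.

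For $r$ comparable to $\la$, it differs from $\varphi_0$ by $O(\la)$. Indeed, the forms $\omega_i$ differ from their linear models by $O(r)$, and the asymptotic error of $D_k$ is $O(\eps/r)$. The forms $e^i$ differ from their models by $O(\la r)$, where we use that $\cL'$ is flat along the Lagrangian surfaces $\Sigma_i$ and, being a square, has trivial holonomy there. Interpolating on $\frac12c_0\la\le r\le c_0\la$ therefore keeps the torsion bounded.
\end{proof}

The metric $g$ of $\varphi$ has bounded diameter. It has uniformly bounded geometry at scale $r$ on local covers which unwrap the short circles. The proportion of the total volume in $\{r\le s\}$ is $O(s^2)$ for $s\ge\la$ and $O(s^3/\la)$ for $\eps\le s\le\la$. We write $\av(f)$ for the average of $f$ over $M_n$.

\section{Existence of nearly parallel $\G_2$-structures}
\label{analysis}

\subsection{Forms which are odd under the half turn}

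For $c_0\la\le s\le2c_0\la$, let $\Omega_s$ be the complement of the region $r<s$ around $L_1$, and put $\Omega=\Omega_{c_0\la}$. The half turn of the circle fibres extends to an involution $\iota$ of $\Omega$ which preserves $\varphi$. We call a form $\beta$ \emph{odd} if $\iota^*\beta=-\beta$.

Outside the cores, let $\rho_t$ be the local circle action of period one and $Z$ its generator. On odd forms, the operator
\begin{equation}
\label{cartan}
\cK\beta=-\frac12\int_0^{1/2}\rho_t^*(Z\lrcorner\,\beta)\,dt
\end{equation}
does not depend on the sign of $Z$. It satisfies $d\cK+\cK d=1$ and has norm $O(\eps)$ on $L^2$.

\begin{lemma}
\label{poincare}
Every exact odd four-form $\beta$ on $\Omega_s$ has an odd primitive of $L^2$-norm at most $C\|\beta\|_{L^2}$.
\end{lemma}

\begin{proof}
We first work on $D_1$ with unit scale. Its odd cohomology, with or without compact supports, is spanned by an $\SO(3)$-invariant odd Thom form $\eta$ of the central sphere. Let $\cK_0$ be \eqref{cartan} multiplied by a cut-off function which is one near infinity and zero on the support of $\eta$. Then $1-d\cK_0-\cK_0d$ is a bounded chain map into the forms supported in a fixed compact domain. We compose it with a homotopy operator of this domain, given by Hodge theory with relative boundary conditions, and add the result to $\cK_0$. This yields a bounded equivariant operator $\cK$ on odd forms which equals \eqref{cartan} near infinity and satisfies
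\[ (d\cK+\cK d)\beta=\beta+\tfrac14\,\eta\int\beta\wedge\eta . \]

We apply $\cK$ fibrewise on the three $D_1$-tubes and use \eqref{cartan} elsewhere. The resulting operator on $\Omega_s$ has norm $O(\eps)$. By equivariance, it anticommutes with the horizontal part of $d$. The remaining non-vertical part of $d$ is contraction with the curvature, which is bounded. Moreover, $\eta$ extends to a closed Thom form $\hat\eta$ on each tube, with coefficients in the twist, by a correction of relative size $O(\eps)$. For exact $\beta$, we obtain
\[ \beta=d\cK\beta+\hat\eta\wedge\gamma+\beta',\qquad\|\gamma\|\le C\|\beta\|,\qquad\|\beta'\|\le C\eps\|\beta\|. \]
Here $\gamma$ is the fibre integral of $-\frac14\beta\wedge\hat\eta$, an exact twisted two-form on $L_1'\cup L_2\cup L_2'$. As $\beta'$ is again exact, we can iterate. It remains to find a primitive of $\gamma$ of norm at most $C\|\gamma\|$.

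We expand $\gamma$ in Fourier modes along the circle fibres over $S_i$, which have length $O(\la)$. On the non-zero modes, Cartan's formula gives a primitive of norm $O(\la)\|\gamma\|$. On $L_1'$ and $L_2'$, there is no zero mode because the twist is non-trivial along the fibres. On $L_2$, the zero mode is $\gamma_0+\gamma_1\wedge e^2$, where $\gamma_1$ is an exact one-form on $S_2$ twisted by $\chi+w$. Write $\gamma_1=df$ with $\|f\|\le C\|\gamma_1\|$ and subtract $d(fe^2)$. What remains is a $\chi$-twisted two-form on the fixed surface $S_2$. It has a bounded primitive, since $H^2(S_2;\bR^\chi)=0$ by \eqref{chi}.
\end{proof}

\begin{lemma}
\label{odd}
Let $\zeta$ be an odd three-form on $\Omega$ such that $d\zeta=-\la\beta$ and $|\beta-*\zeta|\le\frac12|\zeta|$. Then $\|\zeta\|_{L^2(\Omega_{2c_0\la})}\le C_j\la^j\|\zeta\|_{L^2(\Omega)}$ for every $j$.
\end{lemma}

\begin{proof}
Put $I(s)=\int_{\Omega_s}|\zeta|^2$. By Lemma \ref{poincare}, we can write $\zeta=\zeta'+\zeta''$ on $\Omega_s$, with $\zeta''$ closed and $\|\zeta'\|\le C\la I(s)^{1/2}$. Let $f$ be a circle-invariant cut-off function which vanishes near $\partial\Omega_s$, equals one on $\Omega_{s+\la^2}$ and satisfies $|df|\le C\la^{-2}$. The form $f\zeta''+df\wedge\cK\zeta''$ is closed and compactly supported. Hence, its product with the exact form $\beta$ has integral zero, and
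\[ \tfrac12I(s+\la^2)\le\int f\zeta\wedge\beta=\int(f\zeta'-df\wedge\cK\zeta'')\wedge\beta\le C(\la+\eps\la^{-2})\,I(s)\le C\la\, I(s). \]
The assertion follows after $2j$ steps.
\end{proof}

\subsection{The existence theorem}

Fix $\delta=\frac1{10}$ and $0<\alpha<1$. Let $\|\cdot\|$ be the weighted $C^{1,\alpha}$-norm whose leading term is $\sup r^\delta|\xi|$, and let $\|\cdot\|'$ be the weighted $C^{0,\alpha}$-norm whose leading term is $\sup r^{1+\delta}|\xi|$. Both are computed at scale $r$ on the local covers. For a four-form $E$, we put
\[ [E]=\|E\|'+\la^{-1}\|dE\|'+\la^{-1}\av|E| . \]
By \eqref{error} and the volume estimates,
\begin{equation}
\label{errornorm}
[\la\psi-d\varphi]\le C\la\log(1/\la).
\end{equation}

\begin{proposition}
\label{apriori}
There is $\kappa>0$ such that, for all large $n$, no three-form $\xi\neq0$ satisfies
\[ d\xi+\la*\xi=\la A+E,\qquad\|A\|+[E]\le\kappa\|\xi\|, \]
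with $\iota^*E=E$ and $|A-\iota^*A|\le\frac12|\xi-\iota^*\xi|$ on $\Omega$.
\end{proposition}

\begin{proof}
Otherwise, there is a sequence of solutions with $\la\to0$, $\|\xi\|=1$ and $\|A\|+[E]\to0$. Differentiating the equation gives $d*\xi=dA+\la^{-1}dE$. Therefore, $\|(d+d^*)\xi\|'\to0$. By the Schauder estimate, there are points $p$ at which $r^\delta|\xi|$ is bounded below. Passing to subsequences, we distinguish three cases.

(a) Assume that $r(p)/\eps$ is bounded. After rescaling, we obtain a non-zero closed and coclosed form on $\bR^3\times D_k$ which is $O((1+r)^{-\delta})$. If $k=1$, it is $\iota$-invariant by Lemma \ref{odd}, applied to $\xi-\iota^*\xi$, and descends to $\bR^3\times D_0$. This contradicts Lemma \ref{liouville}.

(b) Assume that $r(p)/\eps\to\infty$ and $r(p)\to0$. We rescale by $r(p)$ and unwrap the torus fibres of $N$. In the limit, the coefficients of $r(p)^\delta\xi$ are constant along the circle fibres of $P$. They define a non-zero solution of the flat equation $(d+d^*)\xi=0$ on $\bR^6\setminus Y$, bounded by $C\,{\rm dist}(\cdot,Y)^{-\delta}$. According to the limit of $r(p)/\la$, the set $Y$ is a three-plane, a periodic row of parallel three-planes, or a four-plane. Since $Y$ has codimension at least two and $\delta<1$, the first order equation holds weakly across $Y$. So the coefficients are harmonic on $\bR^6$. Their averages over large balls tend to zero, and they vanish. This is a contradiction.

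(c) Assume that $r(p)$ is bounded below. We write $\xi$ as a polynomial in $e^1,e^2,e^3$. The coefficients converge on $X^\circ$ to closed and coclosed forms of order $r^{-\delta}$, which extend to $X$ as in (b). Thus, the limit is an element $\xi_\infty\neq0$ of $\mathcal V$. For $v\in\mathcal V$, let $\hat v$ be the form on $P$ obtained by cutting off $v$ on $\la^2\le r\le2\la^2$. We have
\[ |d\hat v-\la\mathbf dv|\le C\la^2/r\ \text{ for }r\ge c_0\la,\qquad |d\hat v-\la\mathbf dv|\le C(1+\eps/r^2)\ \text{ for }2\la^2\le r\le c_0\la, \]
and $|d\hat v|\le C\la^{-2}$ for $r\le2\la^2$. The volume estimates give $\av(r^{-\delta}|d\hat v-\la\mathbf dv|)=O(\la^{2-\delta})$. We multiply the equation by $\la^{-1}\hat v$, average and integrate by parts. In the limit, $\xi_\infty$ is $L^2$-orthogonal to $(*\mathbf d+1)v$. This contradicts Lemma \ref{nondeg}.
\end{proof}

\begin{theorem}
\label{np}
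For all large $n$, the manifold $M_n$ admits a nearly parallel $\G_2$-structure of diameter $O(\la)$.
\end{theorem}

\begin{proof}
We may assume $\kappa\le\frac12$. With $E=0$ and $A$ a multiple of $*\xi$, Proposition \ref{apriori} shows that the self-adjoint operator $*d$ on three-forms has no eigenvalue within $\kappa\la$ of $-\la$. Hence, $T=\la(*d+\la)^{-1}$ is a pseudodifferential operator of order zero and has norm at most $1/\kappa$ on $L^2$. For $0\le t\le1$, we consider the problem
\begin{equation}
\label{cont}
d\xi+\la*\xi=\la\,q(\xi)+t(\la\psi-d\varphi),\qquad\|\xi\|\le\la^{1/2}.
\end{equation}
Every solution satisfies $|\xi|\le C\eps^{-\delta}\la^{1/2}\le C\la^{1/5}$. Consequently, $\|q(\xi)\|\le C\la^{1/5}\|\xi\|$, and $|q(\xi)-\iota^*q(\xi)|\le C\la^{1/5}|\xi-\iota^*\xi|$ on $\Omega$. By \eqref{errornorm} and Proposition \ref{apriori}, no solution has $\|\xi\|=\la^{1/2}$.

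The equation and its exterior derivative form an overdetermined elliptic system for $\xi$. Thus, solutions are smooth and, for fixed $n$, the set of $t$ for which \eqref{cont} is solvable is closed. After applying $\la^{-1}T*$, the linearisation is $1-T*Dq(\xi)$. It is elliptic of order zero and invertible on $L^2$, hence also on $C^{1,\alpha}$. So the set is open as well. It contains $t=0$, and we obtain a solution of \eqref{eq}. Since $M_n$ is simply connected by Proposition \ref{homology} below, Lemma \ref{cone} finishes the proof.
\end{proof}

\section{The topology of the manifolds $M_n$}
\label{topology}

Write $M=M_n$. Away from $S$, the map $M\to Q$ is a fibre bundle with fibre $F$. The preimage of a tubular neighbourhood of $S_i$ is a bundle over $S_i$ whose fibre we denote by $W_i$. Filtering by the skeleta of a cell structure of $(Q,S)$, we obtain a spectral sequence
\[ E^2_{p,j}=H_p(Q;\cH_j)\Longrightarrow H_{p+j}(M). \]
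The coefficient system $\cH_j$ has the value $H_j(F)$ on $Q\setminus S$ and $H_j(W_i)$ on $S_i$, related by the inclusions $F\subset W_i$.

Let $x$ and $y$ denote the generators of $\pi_1(F)$. The group $H_2(F)$ is freely generated by the $(y,t)$-torus $f_1$ and the $(x,t)$-torus $f_2$. Let $b$ be the central sphere in a fibre $D_1$ over $L_2$, and let $B\subset M$ be the five-manifold swept out by these spheres. Its normal bundle has orientation character $\chi$.

\begin{lemma}
\label{local}
The group $\pi_1(W_1)$ is infinite cyclic with generator $x$, and $y$ is trivial in it. The same holds for $W_2$ with $x$ and $y$ interchanged. Moreover,
\begin{align*}
H_2(W_1)&=\bZ f_1\oplus\bZ_2f_2, & H_3(W_1)&=\bZ[F],\\
H_2(W_2)&=\bZ f_2\oplus\bZ c, & H_3(W_2)&=\bZ[F]\oplus\bZ(b\times y),
\end{align*}
where $f_1=0$, $f_2=2c+b$ and $c\cdot B=2$ in $W_2$. A disc in $W_2$ bounded by $x$ has odd intersection number with $B$.
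\end{lemma}

\begin{proof}
The space $W_i$ fibres over the circle fibre of $L_i\to S_i$. Its fibre $V_i$ is homotopy equivalent to two spaces $D_k$ joined by a cylinder along their $t$-circles. These are $D_0$ and $D_1$ for $i=1$, and two copies of $D_1$ for $i=2$. So $V_i$ is simply connected.

Let $b'$ be the central sphere at $L_i'$. The Mayer--Vietoris boundary of $f_i$ is twice the $t$-circle. Hence $H_2(V_1)$ has the basis $f_1,b'$. The group $H_2(V_2)$ has a basis $b,b',c$, where the boundary of $c$ is the $t$-circle. Since this circle has order two in the end of $D_1$, we can arrange $c\cdot b=c\cdot b'=2$, and then $f_2=2c+b+b'$. By the description of the twists, the monodromy of $W_i$ fixes $f_i$ and $b$ and negates $b'$. The Wang sequence gives the stated groups, with $b'$ of order two in $W_1$ and $b'=0$ in $W_2$.

The other torus is swept out by the $t$-circle. Pushing it into the $D_1$ at $L_i'$ and filling the circle with a disc, we see that it is homologous to the difference between this disc and its image under $\iota$. This difference is $\pm b'$. Finally, the translation $x$ is the product of the reflections in $x=0$ and $x=\frac12$, and these are represented by meridians of $b$ and $b'$. This proves the last assertion.
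\end{proof}

A loop $\gamma$ in $S_2$ multiplies $b$ by $(-1)^{\chi(\gamma)}$, and it multiplies $f_2$ and $y$ by $(-1)^{w(\gamma)}$. Writing $\bZ^\chi$ for the sign system on $S_2$ defined by $\chi$, we obtain
\begin{equation}
\label{systems}
\cH_1=\cA_1x\oplus\cA_2y,\qquad 0\to\cA_1f_1\oplus\cB f_2\to\cH_2\to\bZ^\chi\to0,\qquad\cH_3=\bZ\oplus\bZ^{\chi+w}.
\end{equation}
The map to $\bZ^\chi$ is half the intersection number with $B$. The system $\cB$ agrees with $\cA_2$ away from $S_1$ and has the value $\bZ_2$ on $S_1$. As this is the twisted homology of a meridian, $H_*(Q;\cB)=H_*(Q\setminus S_1;\cA_2)$. By \eqref{HA} and duality, $H_0(Q;\cB)=\bZ_2$ and $H_1(Q;\cB)=0$.

Let $\beta:H_p(S_2;\bZ_2)\to H_{p-1}(S_2;\bZ^\chi)$ be the Bockstein map. Since $\chi\neq0,w$, we have $H_0(S_2;\bZ^\chi)=\bZ_2$ and $H_1(S_2;\bZ^\chi)=\bZ^6\oplus\bZ_2$. The torsion element is $\beta[S_2]$, and its reduction modulo two is dual to $\chi+w$.

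\begin{lemma}
\label{diff}
\begin{enumerate}[(i)]
\item For suitable orientations, $d^2[Q]=3[\Sigma_1]+2[\Sigma_2]$ in $E^2_{2,1}=H_2(R_1)\oplus H_2(R_2)$.
\item For $a\in H_p(Q;\cA_1)$, the image of $d^2(a\,x)$ in $H_{p-2}(S_2;\bZ^\chi)$ is $\beta\partial a$.
\item If a class in $H_3(M)$ has the image $a\,x+a'y$ in $E^\infty_{2,1}$, then its intersection with $B$ projects to $\partial a\in H_1(S_2;\bZ_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A meridian of $S_i$ lifts to half a meridian of $\Sigma_i$. Along it, the section $x=y=0$ winds $m_i/2$ times around the circle which survives in $W_i$. This gives (i).

To compute $d^2(a\,x)$, we lift $a$ to a family of $x$-circles away from $S_2$ and cap off the circles over the cells of $\partial a$ by two-chains in $W_2$. The intersection numbers of the caps with $B$ form a $\chi$-twisted integral chain $\tilde a$ on $S_2$. By Lemma \ref{local}, it is congruent to $\partial a$ modulo two. The boundary of the capped chain represents $d^2(a\,x)$, and it meets $B$ in the boundary of $\tilde a$. Half of the latter is $\beta\partial a$, which proves (ii).

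For (iii), we choose $a'$ transverse to $S_2$. Its lift meets $B$ only over finitely many points of $S_2$. Chains with coefficients in $\cH_2$ meet $B$ with even multiplicity. So only the caps contribute.
\end{proof}

\begin{proposition}
\label{homology}
The manifold $M$ is $2$-connected, and $H_3(M)\cong\bZ^{17}$.
\end{proposition}

\begin{proof}
The generators $x$ and $y$ of $\pi_1(F)$ die in $W_2$ and $W_1$, and $\pi_1(F)$ surjects onto $\pi_1(W_i)$. Hence $\pi_1(M)=\pi_1(Q)=1$.

We have $E^2_{2,0}=E^2_{1,1}=0$. By \eqref{chi}, there are loops in $S_2$ on which $(\chi,w)$ takes the values $(1,0)$ and $(1,1)$. They send $c$ to $c+b$ and to $-c$. So $E^2_{0,2}$ is generated by $c$ and maps isomorphically to $H_0(S_2;\bZ^\chi)=\bZ_2$. Since $\partial$ maps onto $H_1(S_2;\bZ_2)$, Lemma \ref{diff}(ii) shows that $c$ is a boundary. Thus $H_2(M)=0$.

In degree three, we have $E^2_{3,0}=0$, and three terms remain.

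(a) By \eqref{systems}, the group $E^\infty_{0,3}$ is generated by $[F]$ and by $b\times y$, which has order at most two. By Lemma \ref{diff}(i), we have $E^3_{4,0}=0$. So no four-cycle has non-zero degree over $Q$, and $[F]$ is a torsion class.

(b) The group $E^2_{1,2}$ is a subgroup of finite index in $H_1(S_2;\bZ^\chi)$. By Lemma \ref{diff}(ii), the image of the finite group $E^2_{3,1}$ is exactly its torsion subgroup. Thus $E^\infty_{1,2}\cong\bZ^6$.

(c) The group $E^\infty_{2,1}$ has finite index in $\bZ^{12}/\bZ(6K_1+4K_2)$. The latter has rank $11$. Its only non-zero torsion element is $3K_1+2K_2$, since this vector is primitive.

It follows that $b_3(M)=17$. Suppose that a torsion class of $M$ has the image $3K_1+2K_2$. Its intersection with $B$ projects to a torsion class in $H_1(S_2;\bZ^\chi)$ which reduces to $\partial K_1\neq0$, by Lemma \ref{diff}(iii). This is excluded by \eqref{chi}. Therefore, the torsion subgroup of $H_3(M)$ is $E^\infty_{0,3}$.

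Now we use that the linking form is non-degenerate. Since $E^3_{4,0}=0$, a multiple of any class in $E^\infty_{0,3}$ bounds a chain over the three-skeleton of $Q$. Such a chain misses a generic fibre. So $[F]$ links all torsion classes trivially and vanishes. Twice the cycle $b\times y$ bounds a chain over a loop in $S_2$, and this chain misses the copy of $b\times y$ over a point outside the loop. So $b\times y$ vanishes as well.
\end{proof}

\begin{proposition}
\label{pont}
We have $d(M)\in\{6,12\}$.
\end{proposition}

\begin{proof}
We identify $H^4(M)$ with $H_3(M)$ and orient $L$ by $\varphi$. Each component of $L$ defines a rational homology class in its tube, which we take to be $\iota$-invariant in the $D_1$-tubes. By the previous proof, a rational class is determined by its image in $E^\infty_{2,1}$ and its intersection with $B$. Hence $[L_i']=[L_i]$, and Lemma \ref{diff}(i) gives $3[L_1]+2[L_2]=0$. The two signs agree because the flux has the same sign at all components, as was checked in Proposition \ref{approxprop}.

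On $P/\Gamma$, the tangent bundle is the sum of $TX$ and a flat bundle. Choose an invariant connection on $TX$ which is pulled back from $\Sigma_i$ near $\Sigma_i$. Its Pontryagin form vanishes near the tubes and comes from $Q$. It is therefore exact on $M$, since $[F]=0$. We extend the connection over the tubes by means of an $\SO(3)$-invariant connection on $TD_0$ which is flat near infinity, and its lift to $D_1$. The Pontryagin form of this extension is compactly supported in the tubes and is $\iota$-invariant.

Its integral over a fibre $D_k$ can be computed with the hyperk\"ahler metric, since the two connections differ by $O(r^{-2})$. For this metric, the Pontryagin form is $-2$ times the Euler form, and the boundary term in the Gauss--Bonnet formula tends to zero. So the integral is $-2(k+1)$, and
\[ \pm p_M=(1+2)[L_1]+(2+2)[L_2]=-3[L_1]. \]

The class $[L_1]$ is integral, because the $y$-direction defines a section of the bundle of central projective planes. Hence $3$ divides $d(M)$. The image of $[L_1]$ in $E^\infty_{2,1}$ is $\pm2K_1$. Since the $K_i$ are primitive, there is an integral functional with the values $2$ on $K_1$ and $-3$ on $K_2$. It is defined on $E^\infty_{2,1}$ and takes the value $\pm12$ on $p_M$. So $d(M)$ divides $12$, and it is even.
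\end{proof}

\section{Metrics with holonomy $\G_2$ on the manifolds $M_n$}
\label{tcs}

In this section, $X$ denotes a variable K3 surface. Let $\Lambda$ be the lattice with basis $H_1,H_2,C_1,C_2$ and Gram matrix
\[ \begin{pmatrix}0&3&2&2\\3&2&4&4\\2&4&-2&6\\2&4&6&-2\end{pmatrix}. \]
We put
\[ H=H_1+H_2,\qquad C_3=2H_1+3H_2-C_1-C_2,\qquad k=H+2C_1+C_2,\qquad k'=k+H_2 . \]
Then $C_3^2=-2$. Let $v\mapsto\bar v$ be the orthogonal projection onto the plane spanned by $H_1$ and $H_2$. We have $\bar C_1^2=\bar C_2^2=\frac{40}9$ and $\bar C_3^2=\frac{70}9$. If $v\in\Lambda$ has the coefficients $s$ and $t$ at $C_1$ and $C_2$, then
\begin{equation}
\label{perp}
\bar v^2-v^2=\tfrac19(58s^2-28st+58t^2).
\end{equation}
The smallest non-zero values of this form are $\frac{58}9$ and $\frac{88}9$. The lattice spanned by $H_1$ and $H_2$ contains no root, that is, no class of square $-2$.

\begin{lemma}
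\label{block}
Let $X$ be a K3 surface whose Picard lattice contains $\Lambda$ primitively. Suppose that, for every Picard class outside $\Lambda$, the component orthogonal to $\Lambda$ has square less than $-2$. After changing the embedding by a sign and reflections in roots, $X$ is the fibre of a building block $Z$ with lattice $\Lambda$ as in section \ref{tcsprelim}. The classes $k$ and $k'$ are restrictions of K\"ahler classes of $Z$, and they have integral lifts on which $c_2(Z)$ takes the values $36$ and $54$.
\end{lemma}

\begin{proof}
Every Picard class $v$ outside the span of $H_1$ and $H_2$ satisfies $\bar v^2>v^2+2$. In particular, $\bar v^2>0$ for every root. So we may assume that $H$ is ample. Then every non-zero effective class projects to a non-zero vector in the closed positive cone. It follows that $H_1$ and $H_2$ are nef and that $H_2-H_1$ is not effective. Every non-zero isotropic class has degree at least three in absolute value, so $H$ is very ample by \cite{SD}. By the base point free pencil trick, $H^0(H_1)\otimes H^0(H_2)\to H^0(H)$ is injective, hence bijective. Therefore, $X$ embeds in $Y_3=\bP^1\times\bP^2$. Its bidegree is $(2,3)$, so it is anticanonical.

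We claim that the effective classes $C_i$ are smooth rational curves. Assume first that the Picard lattice is $\Lambda$. If $C_i$ is reducible, it has a component $v$ with $v^2=-2$, $v\cdot C_i<0$ and $\bar v^2<\bar C_i^2$. By \eqref{perp}, this requires $i=3$, $\bar v^2=\frac{40}9$ and $|s|+|t|=1$. But then the reversed Schwarz inequality gives $9\,v\cdot C_3\ge\sqrt{2800}-44>0$, a contradiction. Thus $C_i$ is irreducible. Consequently, the class $2H+(H\cdot C_i)C_i$ is orthogonal to $C_i$ and positive on all other roots of $\Lambda$ of positive degree. In general, a root outside $\Lambda$ has a component in $\Lambda\otimes\bR$ of positive square, so it has constant sign on the positive cone of $\Lambda$. The class $2H+(H\cdot C_i)C_i$ therefore remains nef and is orthogonal to no root but $\pm C_i$. The claim follows.

Let $Y_{i-1}$ be the blow-up of $Y_i$ along $C_i$, for $i=3,2,1$, and put $Z=Y_0$. The strict transform of $X$ in $Y_i$ is anticanonical and isomorphic to $X$, with normal bundle $C_1+\dots+C_i$. In $Z$, it is thus a fibre of a morphism to $\bP^1$. We have $H^3(Z)=0$, and $H^2(Z)$ has a basis consisting of $H_1$, $H_2$ and the total transforms $E_i$ of the exceptional divisors. These restrict to $H_1$, $H_2$ and $C_i$, and $[X]=2H_1+3H_2-\sum E_i$. So $Z$ is a building block of the required kind.

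Suppose that $A$ is ample on $Y_{i+1}$ and that the class $A+[X]$ on $Y_i$ has ample restriction to $X$. Then $A+t[X]$ is ample for small $t>0$ and nef for $t$ slightly larger than one, so $A+[X]$ is ample. The classes $H+C_1+C_2$ and $k$ are ample on $X$, as they are positive on $C_1$ and $C_2$. Applying the observation twice, we see that $k$ is the restriction of an ample class on $Y_1$. The same then holds for $k'$ and for all nearby classes. Pulling back to $Z$ and subtracting a small multiple of $E_1$, we obtain the required K\"ahler classes.

For the blow-up $\pi$ of a threefold along a curve $C$, we have $c_2=\pi^*(c_2+C)-\pi^*c_1\cdot E$. Starting from $c_2(Y_3)=6H_1H_2+3H_2^2$, we find that $c_2(Z)$ takes the values $12$, $18$, $-2$ and $10$ on $H_1$, $H_2$, $E_1$ and $E_2$. This gives $36$ and $54$.
\end{proof}

\begin{proposition}
\label{g2}
For $d=6$ and for $d=12$, there is a closed $2$-connected manifold $M$ with holonomy $\G_2$ such that $H^4(M)\cong\bZ^{17}$ and $d(M)=d$.
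\end{proposition}

\begin{proof}
Put $v_1=H_1$, $v_2=H+C_1$ and $v_3=H_2$. Together with either $k$ or $k'$, these classes form a basis of $\Lambda$. We take two copies $\Lambda_\pm$ of $\Lambda$ and choose
\begin{align*}
(k_+,k_-)&=(k,k), & (s_1,s_2,s_3)&=(1,-1,1) & &\text{for }d=12,\\
(k_+,k_-)&=(k,k'), & (s_1,s_2,s_3)&=(1,1,-1) & &\text{for }d=6.
\end{align*}
We extend the two forms to $W=\Lambda_+\oplus\Lambda_-$ by declaring $k_\pm$ orthogonal to $\Lambda_\mp$ and setting $v_i^+\cdot v_j^-=s_i\,\delta_{i+j,4}$.

Let $v=\sum a_iv_i^\mp+a_0k_\mp$ be orthogonal to $k_\mp$. Its component orthogonal to $\Lambda_\pm$ has square $-\Pi(a_1,a_2,a_3)$, where $\Pi$ is one of the three quadratic forms in the appendix. Each of them is greater than $\frac25\sum a_i^2$ for $v\neq0$. In particular, $W$ is an even lattice of signature $(2,6)$. If $v$ is integral, the orthogonality to $k$ or $k'$ means that
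\[ 9a_1+34a_2+17a_3\equiv0\pmod{58}\qquad\text{or}\qquad12a_1+43a_2+19a_3\equiv0\pmod{94}, \]
respectively. Neither congruence has a solution with $0<\sum a_i^2\le4$. Hence $\Pi>2$ for all integral $v\neq0$.

By \cite{Ni}, the lattice $W$ embeds primitively in the K3 lattice. Choose a generic positive class $k_0\in W^\perp\otimes\bR$, and let $X_\pm$ be a marked K3 surface whose period plane is spanned by $k_\mp$ and $k_0$. Its Picard lattice is $\Lambda_\pm\oplus(\Lambda_\mp\cap k_\mp^\perp)$. We have just verified the hypothesis of Lemma \ref{block} for this lattice. So we can choose the markings such that $X_\pm$ is the fibre of a block $Z_\pm$ and $k_\pm$ is the restriction of a K\"ahler class. By the Torelli theorem, $X_-$ is a hyperk\"ahler rotation of $X_+$ for suitable orientations of the period planes. This is a matching.

We apply Proposition \ref{tcsprop}. Since $W$ is primitive, $H^2(M)=0$ and $H^3(M)$ is free, so $M$ is $2$-connected. We have $\Lambda_\pm\cap T_\mp=\bZ k_\pm$, which gives $b_3=1+14+1+1=17$. The maps $\Lambda_\mp\to\Lambda_\pm^*$ have free cokernel, so $H^4(M)$ is free. Finally, $c_2(Z)\cdot[X]=24$. Thus $d(M)$ equals $\gcd(24,36)=12$ in the first case and $\gcd(24,36,54)=6$ in the second.
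\end{proof}

We can now prove the main result.

\begin{theorem}
\label{main}
There is a closed $2$-connected seven-manifold $M$ which admits both
\begin{enumerate}[(i)]
\item a Ricci-flat metric with holonomy $\G_2$, and
\item a sequence of nearly parallel $\G_2$-structures, whose metrics satisfy ${\rm Ric}=6g$ and have diameters tending to zero.
\end{enumerate}
It is the connected sum of sixteen copies of $S^3\times S^4$ and an $S^3$-bundle over $S^4$ with Euler number zero and Pontryagin number $12$ or $24$.
\end{theorem}

\begin{proof}
By Propositions \ref{homology} and \ref{pont} and the classification in section \ref{tcsprelim}, each $M_n$ is diffeomorphic to one of the two manifolds of Proposition \ref{g2}. The same classification identifies these with the stated connected sums. One of them occurs for infinitely many $n$, and Theorem \ref{np} provides the nearly parallel structures.
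\end{proof}

By the result of \cite{Le} quoted in the introduction, $M$ admits no Sasaki--Einstein metric. Hence all these nearly parallel structures are proper, that is, their cones have holonomy $\Spin(7)$.

\section{Appendix}

The form on $k^\perp\subset\Lambda\otimes\bR$, in the coordinates $a_i$ of the proof of Proposition \ref{g2}, is $-G$, where $G_{ij}=(k\cdot v_i)(k\cdot v_j)/k^2-v_i\cdot v_j$. The matrix $G'$ is defined in the same way with $k'$. We have $k^2=58$, $k'^2=94$ and
\begin{align*}
G&=\frac1{58}\begin{pmatrix}81&16&-21\\16&112&56\\-21&56&173\end{pmatrix}, &
G^{-1}&=\frac1{352}\begin{pmatrix}280&-68&56\\-68&234&-84\\56&-84&152\end{pmatrix},\\
G'&=\frac1{94}\begin{pmatrix}144&46&-54\\46&157&-29\\-54&-29&173\end{pmatrix}, &
G'^{-1}&=\frac1{352}\begin{pmatrix}280&-68&76\\-68&234&18\\76&18&218\end{pmatrix}.
\end{align*}
Let $J$ be the matrix $(v_i^+\cdot v_j^-)$. Table \ref{forms} lists the forms $\Pi$, rounded to three decimals. For $d=12$, the matrix $J$ is symmetric and the same form occurs on both sides. In the first two rows, $\Pi-\frac25$ is strictly diagonally dominant. In the last row, its leading principal minors exceed $0.37$, $0.27$ and $0.19$.

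\begin{table}[ht]
\caption{The quadratic forms $\Pi$}
\label{forms}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
$d$ & Formula & Matrix\\ \hline
$12$ & $G-J^{T}G^{-1}J$ & $\begin{matrix}0.965&0.037&-0.521\\0.037&1.266&0.772\\-0.521&0.772&2.187\end{matrix}$\\ \hline
$6$ & $G'-J^{T}G^{-1}J$ & $\begin{matrix}1.100&0.251&-0.415\\0.251&1.005&-0.115\\-0.415&-0.115&1.045\end{matrix}$\\ \hline
$6$ & $G-JG'^{-1}J^{T}$ & $\begin{matrix}0.777&0.225&-0.146\\0.225&1.266&0.772\\-0.146&0.772&2.187\end{matrix}$\\ \hline
\end{tabular}
\end{table}

\end{document}
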